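\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
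\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\FEt}{\mathrm{FEt}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\et}{\mathrm{\acute et}}

\title{Configurations on the affine line and the motivic Steinberger theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime, invertible on the base scheme. We prove that the mod $p$ motivic dual Steenrod algebra is freely generated by one element under the power operations indexed by configurations on the affine line. We deduce a motivic Hopkins--Mahowald theorem: $H\F_p$ is a Thom spectrum over the space of such configurations labelled by the circle. Both statements fail over every scheme on which $p$ is not invertible.
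\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mod $p$ homology of an $\mathcal E_2$-algebra carries operations indexed by configurations of points in the plane. On classes of odd degree, the basic ones are the Dyer--Lashof operation $Q_1$ and its Bockstein. They give a very small description of the dual Steenrod algebra $\cA_*$.

To state it, write $D_{2,n}(X)$ for the $n$-th summand of the free $\mathcal E_2$-algebra on $X$, and denote conjugation by a bar. If $p=2$, put $\tau_k=\zeta_{k+1}$ and $\xi_k=\zeta_k^2$, where the $\zeta_k$ are Milnor's generators. By a \emph{monomial} we mean a finite product
\[
\prod_{k\ge0}\bar\tau_k^{\epsilon_k}\prod_{k\ge1}\bar\xi_k^{a_k},\qquad \epsilon_k\in\{0,1\},\quad a_k\ge0 .
\]
Its \emph{length} is $\sum_k(\epsilon_k+a_k)p^k$, where $a_0=0$.

\begin{theorem}[Steinberger {\cite[III.2.2--2.3]{BMMS}}, F.~Cohen {\cite[III]{CLM}}]\label{thm:classical}
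Up to units, $Q_1\bar\tau_k=\bar\tau_{k+1}$ and $\beta Q_1\bar\tau_k=\bar\xi_{k+1}$. The map $H_*D_{2,n}(S^1)\to\cA_*$ induced by $\tau_0$ is injective, and its image is spanned by the monomials of length $n$.
\end{theorem}

Thus $\tau_0$ generates $\cA_*$, and it does so \emph{freely}. Freeness is what lies behind the theorem of Mahowald and Hopkins \cite{Mah}, \cite[\S4]{MNN}: the double loop map $\Omega^2S^3\to B\GL_1(\mathbb S_{(p)})$ determined by the unit $1-p$ has Thom spectrum $H\F_p$. For $p=2$ there is no need to localize. Equivariant versions are due to Behrens--Wilson \cite{BW} and Hahn--Wilson \cite{HW}.

In motivic homotopy theory, power operations come from the normed spectra of Bachmann--Hoyois \cite{BH}. Bachmann, Elmanto and Heller \cite{BEH2} constructed such operations for $p=2$. They proved that $\tau_0$ generates the mod $2$ motivic dual Steenrod algebra over any scheme on which $2$ is invertible, and in \cite{BEH3} they deduced a splitting theorem. Bachmann, Burklund, Dundas and {\O}stv{\ae}r \cite{BBDO} developed the mod $2$ operations further over algebraically closed fields, and Tausendpfund \cite{Tau} constructed $C_p$-power operations on $\mathrm{MGL}$.

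The search for a motivic Hopkins--Mahowald theorem is complicated by the $\tau$-torsion found in motivic Hochschild homology by Dundas, Hill, Ormsby and {\O}stv{\ae}r \cite{DHOO}. Recently Cranford \cite{Cra} exhibited $H\F_p$ over $\C$ as a Thom spectrum relative to $\mathrm{MGL}^\wedge_p$. He left open whether $H\F_2$, over a given field, is the Thom spectrum of a spherical fibration \cite[Question 1.1]{Cra}.

We now describe our results. Let $H=H\F_p\in\SH(S)$ be Spitzweck's motivic cohomology spectrum and put $\cA_{**}=\pi_{**}(H\wedge H)$. Let $D_n$ be the motivic extended power of \cite{BEH1}, which is indexed by all finite \'etale schemes of degree $n$. Using only the finite \'etale subschemes of $\A^1$, we obtain a \emph{planar extended power} $C_n$, with a map $C_n\to D_n$. Since $H\wedge H$ is normed, $\tau_0\in\cA_{1,0}$ induces maps
\[
\theta\colon\ \bigoplus_{n\ge0}H\wedge C_n(S^1)\longrightarrow\bigoplus_{n\ge0}H\wedge D_n(S^1)\xrightarrow{\ \theta^\infty\ }H\wedge H .
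\]
Finally, let $\cK$ be the simplicial smooth scheme of configurations on $\A^1$ labelled by $S^1$. It is an algebraic form of Segal's model for $\Omega^2S^3$ \cite{Seg}. In \S\ref{sec:thom} we equip it with a spherical fibration ($p$-local if $p$ is odd) and a Thom class $t\colon\Th(\cK)\to H$.

\begin{theorem}[see Theorems \ref{thm:free}, \ref{thm:HM} and \ref{thm:char}]\label{thm:main}
For any prime $p$ and any scheme $S$, the following are equivalent.
\begin{enumerate}
\item The prime $p$ is invertible on $S$.
\item The class $\tau_0$ generates $\cA_{**}$ under normed power operations; that is, $\theta^\infty$ is surjective on $\pi_{**}$.
\item The class $\tau_0$ generates $\cA_{**}$ freely under planar power operations; that is, $\theta$ is an equivalence.
\item The Thom class $t\colon\Th(\cK)\to H$ is an equivalence.
\end{enumerate}
\end{theorem}

For $p=2$, the implication (1)$\Rightarrow$(2) is the main theorem of \cite{BEH2}. To our knowledge it is new for odd $p$, and (3) and (4) are new for every $p$. Statement (4) answers Cranford's question positively for all fields of characteristic different from $2$.

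The converse implications are the easy part. That \'etale norms give too few operations at the characteristic is observed by Bachmann and Hopkins \cite{BHop}, who describe free normed algebras there. We include a short direct proof.

We do not prove that $\cK$ is equivalent to $\Omega^{2,1}S^{3,1}$. Nor do we decide whether, in characteristic $p$, the spectrum $H$ is a Thom spectrum over some other space.

\subsection{Planar power operations}
Two operations suffice to generate $\cA_{**}$, just as in Theorem \ref{thm:classical}.

\begin{theorem}[see \S\ref{sub:ops}]\label{thm:ops}
Let $p$ be invertible on $S$. Every normed $H$-algebra $E$ has natural operations
\[
Q\colon\pi_{2w+1,w}E\to\pi_{2w'+1,w'}E,\qquad R\colon\pi_{2w+1,w}E\to\pi_{2w',w'}E,\qquad w'=pw+p-1,
\]
such that the products
\[
\prod_{k\ge0}(Q^{\circ k}\tau_0)^{\epsilon_k}\prod_{k\ge1}(RQ^{\circ(k-1)}\tau_0)^{a_k},\qquad\epsilon_k\in\{0,1\},\quad a_k\ge0,
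\]
form a basis of $\cA_{**}$ over $H_{**}$.
\end{theorem}

\subsection{Outline of the paper and guide to the proof}
The main task is to determine the motive $M_n=H\wedge C_n(S^1)$. Complex realization alone cannot do this, because it sees neither weights nor $\tau$-torsion. We proceed as follows.
\begin{enumerate}
\item In \S\ref{sec:planar} we show that $M_n$ is a mixed Tate motive over $\Z[1/p]$. This reduces its computation to the base $\C$.
\item In \S\ref{sec:motive} we show that over $\C$ it is a twisted dual of the $n$-th symmetric power of $S^{3,2}$. A transfer argument then rules out $\tau$-torsion.
\item Steenrod operations on the symmetric powers bound the weights of $M_n$ from one side, and $\theta$ bounds them from the other. The two bounds agree, which gives freeness in \S\ref{sec:steinberger}.
\item In \S\ref{sec:thom} we deduce that $t$ is a homology equivalence. We then construct a multiplication on $\Th(\cK)$, and use it to show that $t$ is an equivalence, with no completion.
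\end{enumerate}
Characteristic $p$ is treated in \S\ref{sec:char}. The appendices contain facts about Tate motives and a base change lemma.

Step (2) has two sources. The duality is modelled on the topological duality between configuration spaces and symmetric products, as in L\"offler--Milgram \cite{LM}. The transfer argument adapts the one Voevodsky \cite{Voe} uses for proper Tate motives, a class that does not contain the motive of $S^{3,2}$. For earlier work on motives of configuration spaces, including stabilization maps, see Horel--Palmer \cite{HP}.

\subsection{Notation and conventions}
Schemes are quasi-compact and quasi-separated. We write $S^1=S^{1,0}$, $T=S^{2,1}$ and $[k]=\{1,\dots,k\}$. The spectrum $H$ is normed over $\Z$ \cite[\S13]{BH}. Its formation, and that of $D_n$, $B_\et\Sigma_n$ and normed structures, is compatible with base change \cite{Spi,BEH1,BEH3}. We regard $H\wedge H$ as an $H$-algebra through the left factor.

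The classes $\tau_k$ and $\xi_k$ have bidegrees $(2p^k-1,p^k-1)$ and $(2p^k-2,p^k-1)$. The products $\prod\tau_k^{\epsilon_k}\prod\xi_k^{a_k}$ form a basis of the $H$-module $H\wedge H$. This is due to Spitzweck \cite{Spi} over $\Z[1/p]$, and to Bachmann--Hopkins \cite[Theorem 7.1]{BHop} in general.

We write $\re$ for base change to $\C$ followed by complex realization. It sends $H$ to $H\F_p$. It sends the motivic Steenrod operations and Milnor generators to their classical namesakes, with $P^i=\mathrm{Sq}^{2i}$ if $p=2$ \cite[\S\S3.3--3.4]{Voe}. On a Noetherian scheme of finite dimension, equivalences in $\SH$ can be checked on residue fields \cite[Proposition B.3]{BH}. The terms \emph{free} and \emph{finite type}, the category $\cT$ and the numbers $w_d$ are defined in Appendix \ref{app:tate}.

\section{Planar extended powers}\label{sec:planar}

Let $\Conf_n\subset\A^n$ be the scheme of monic polynomials of degree $n$ with invertible discriminant. Its $U$-points are the closed subschemes of $\A^1_U$ that are finite \'etale of degree $n$ over $U$. We have $\Conf_n=F_n/\Sigma_n$, where $F_n$ is the ordered configuration space of $\A^1$. For $\lambda\in\N^k$, let $\A^\lambda$ be the affine space of tuples of monic polynomials of degrees $\lambda_1,\dots,\lambda_k$. Let $\Conf_\lambda\subset\A^\lambda$ be the open subscheme where their product lies in $\Conf_{|\lambda|}$.

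\begin{definition}
Let $f\colon Y\to\Conf_n$ be the universal finite \'etale scheme and $\pi\colon\Conf_n\to S$ the structure map. The \emph{planar extended power} of $X\in\SH(S)$ is
\[
C_n(X)=\pi_\sharp f_\otimes(X_Y).
\]
\end{definition}

In the language of \cite{BEH1}, this is the generalized power attached to $\Conf_n\to B_\et\Sigma_n$. It commutes with base change and maps naturally to $D_n(X)$. So if $E$ is normed, any $x\colon X\to E$ induces
\[
\theta_n^x\colon C_n(X)\to D_n(X)\to D_n(E)\to E .
\]
When $E$ is a normed $H$-algebra we also write $\theta_n^x$ for the $H$-linear extension. The map $\theta$ is the sum of the maps $\theta_n=\theta_n^{\tau_0}$.

The vector bundle $f_*\mathcal O_Y$ has the basis $1,x,\dots,x^{n-1}$. Hence
\begin{equation}\label{eq:periodic}
f_\otimes(T)\simeq T^n\qquad\text{and}\qquad C_n(T\wedge X)\simeq T^n\wedge C_n(X).
\end{equation}

Norms preserve sifted colimits and are given on schemes by Weil restriction \cite[\S3]{BH}. So if $X$ is the realization of a simplicial pointed scheme with terms $(Z_k)_+$, where $Z_k$ is smooth and quasi-projective, then
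\begin{equation}\label{eq:model}
C_n(X)\simeq\big|\big((F_n\times Z_\bullet^n)/\Sigma_n\big)_+\big| .
\end{equation}
For $X=S^1$ we take $Z_k=[k]$, and the terms in \eqref{eq:model} are the schemes $\coprod_{\lambda\in\N^k,\,|\lambda|=n}\Conf_\lambda$. For a pointed scheme $(Z,z)$ we take the simplicial cone on $\{z\}_+\to Z_+$, for which $Z_k=Z\amalg[k]$. Smash products of these give models for all $S^{a,b}$ with $a\ge b\ge0$.

\begin{lemma}\label{lem:betti}
Let $E$ be a normed spectrum over $\Z[1/p]$ and let $x\colon S^{a,b}\to E$ with $a\ge b\ge0$. Then $\re\,C_n(S^{a,b})\simeq D_{2,n}(S^a)$. Under this equivalence, $\re\,\theta_n^x$ is the map induced by $\re\,x$ and the $\mathcal E_2$-structure underlying the $\mathcal E_\infty$-ring $\re\,E$.
\end{lemma}

\begin{proof}
Put $X=S^{a,b}$ and consider the maps $C_n(X)\to D_n(X)\leftarrow(X^{\wedge n})_{h\Sigma_n}$. The three objects are given by formula \eqref{eq:model} with, respectively, $F_n$, the colimit over $d$ of the ordered configuration spaces of $\A^d$, and the simplicial set $E\Sigma_n$ \cite{BEH1}. The last two realize to contractible free $\Sigma_n$-spaces. So the second map realizes to an equivalence, and the first to the standard map from $D_{2,n}(S^a)$ to the classical extended power. The composite $(X^{\wedge n})_{h\Sigma_n}\to D_n(X)\to E$ is induced by the underlying $\mathcal E_\infty$-structure of $E$. This structure is preserved by the cocontinuous symmetric monoidal functor $\re$.
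\end{proof}

\begin{proposition}\label{prop:tate}
Over $\Z[1/p]$, the motive $M_n=H\wedge C_n(S^1)$ lies in $\cT$.
\end{proposition}

\begin{proof}
The simplicial object \eqref{eq:model} for $S^1$ is $n$-skeletal, so it suffices to treat $H\wedge\Conf_{\lambda+}$. For a scheme $\pi\colon Z\to\operatorname{Spec}\Z[1/p]$ of finite type, put $h_c(Z)=\pi_!H$. Since $\Conf_\lambda$ is open in an affine space, $H\wedge\Conf_{\lambda+}\simeq T^{|\lambda|}\wedge h_c(\Conf_\lambda)$. We show that $h_c(\Conf_\lambda)\in\cT$ by induction on $|\lambda|$, for all $k$ at once.

A geometric point of $\A^\lambda$ is a finite subset of $\A^1$, each point of which has a multiplicity vector $v\in\N^k\setminus0$. For each function $\mu\colon\N^k\setminus0\to\N$ with $\sum_v\mu(v)v=\lambda$ there is a finite morphism
\[
\A^\mu\to\A^\lambda,\qquad(g_v)_v\mapsto\Big(\prod_vg_v^{v_i}\Big)_i .
\]
Let $Z_r\subset\A^\lambda$ be the reduced union of the images of those with $|\mu|\le r$. It is the locus with at most $r$ distinct points. The induced morphism
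\[
\coprod_{|\mu|=r}\Conf_\mu\longrightarrow Z_r\setminus Z_{r-1}
\]
is finite and bijective on geometric points, so it is a universal homeomorphism. A universal homeomorphism of $\Z[1/p]$-schemes induces an equivalence on $\SH(-)_{(p)}$ \cite[Theorem 2.1.1]{EK}, hence on $h_c$. By induction and localization, $h_c(Z_{|\lambda|-1})\in\cT$. Since $\Conf_\lambda=\A^\lambda\setminus Z_{|\lambda|-1}$ and $h_c(\A^\lambda)=T^{-|\lambda|}\wedge H$, the result follows.
\end{proof}

\section{The motive of a planar extended power}\label{sec:motive}

In this section the base is $\C$. We identify $H$-modules with $\DM=\DM(\C,\F_p)$, and use motivic notation: $\otimes$, $T^a[b]$, and $M(Z)$ for the motive of a variety $Z$. By cdh descent, $M(Z)$ is also the motive of a simplicial smooth scheme. So its cohomology has products and Steenrod operations, and $M(Z)^\vee$ is the direct image of $H\in\SH(Z)$.

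\subsection{Symmetric powers}
We recall what we need from Voevodsky \cite{Voe}. Let $\cV$ be the $(\mathrm{Nis},\A^1)$-homotopy theory of finite correspondences with $\F_p$-coefficients between quasi-projective $\C$-schemes. Let $\cV_{\mathrm{sm}}$ be its analog for smooth schemes. By \cite[\S1]{Voe}, $\cV_{\mathrm{sm}}$ is a full subcategory of $\DM$, and the restriction functor $i^*\colon\cV\to\cV_{\mathrm{sm}}$ has a fully faithful left adjoint $i_!$. The functor $i^*$ preserves colimits. It defines a symmetric monoidal functor $M\colon\cV\to\DM$ that sends a scheme to its motive. We suppress $i_!$ from the notation for Tate objects. In particular $T^m[-1]\in\cV$ for $m\ge1$, as the reduced motive of $\A^m\setminus0$.

\begin{theorem}[Voevodsky {\cite[\S\S2.2--2.4]{Voe}}]\label{thm:voe}
There are functors $S^n\colon\cV\to\cV$ with the following properties.
\begin{enumerate}
\item On schemes, $S^nZ=\Sym^nZ=Z^n/\Sigma_n$. On simplicial objects, $S^n$ is computed termwise.
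\item There are natural equivalences $S^n(X\oplus X')\simeq\bigoplus_{a+b=n}S^aX\otimes S^bX'$.
\item If $G\subset\Sigma_n$ has index prime to $p$, then $S^n$ is a retract of the analogous functor extending $Z\mapsto Z^n/G$. For $n<p$, the object $S^nX$ is the image of the symmetrizer on $X^{\otimes n}$.
\item For $m\ge1$, each $S^n(T^m)$ is a sum of objects $T^a[b]$. Moreover
\[
S^p(T^m)\simeq T^{pm}\oplus R_m,\qquad R_m=\bigoplus_{i=1}^{m-1}\big(T^{m+i(p-1)}\oplus T^{m+i(p-1)}[1]\big).
\]
\end{enumerate}
\end{theorem}

The suspension $X[1]$ is the realization of a simplicial object with terms $X^{\oplus k}$. By (1) and (2), the skeletal filtration of $S^n(X[1])$ has graded pieces
\begin{equation}\label{eq:bar}
\bigoplus_{\lambda_1+\dots+\lambda_k=n,\ \lambda_i\ge1}\big(S^{\lambda_1}X\otimes\dots\otimes S^{\lambda_k}X\big)[k],\qquad1\le k\le n,
\end{equation}
naturally in $X$. The first piece is $(S^nX)[1]$.

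\begin{lemma}\label{lem:desuspend}
Let $c$ be a map in $\cV$ such that $c[2]$ is an equivalence. Then $MS^n(c)$ is an equivalence for all $n$.
\end{lemma}

\begin{proof}
It suffices to show that if $MS^n(c[1])$ is an equivalence for all $n$, then so is $MS^n(c)$. We use induction on $n$. By the inductive hypothesis, $c$ induces equivalences on the motives of the pieces \eqref{eq:bar} with $k\ge2$. As $\DM$ is stable, it does so for $k=1$ too.
\end{proof}

\begin{proposition}\label{prop:split}
For all $m\ge1$ and $n\ge0$, the motive $MS^n(T^m[-1])$ is finite free.
\end{proposition}

\begin{proof}
Put $X=T^m[-1]$ and $Y=S^pX$. We first compute $Y$. A transposition acts on $X^{\otimes j}$ by $-1$, so $S^jX=0$ for $2\le j<p$. Thus \eqref{eq:bar} for $n=p$ reduces to a cofiber sequence
\[
Y[1]\longrightarrow S^p(T^m)\xrightarrow{\ \varphi\ }X^{\otimes p}[p]=T^{pm}.
\]
The components of $\varphi$ on $R_m$ lie in groups $H^{a,b}(\C)$ with $a>0$, so they vanish. The component on $T^{pm}$ is a scalar. If it were zero, then $MY$ would have a summand $T^{pm}[-1]$, of degree $2pm-1$. This is impossible: $MY$ is a summand of $M(\Sym^p(\A^m\setminus0))$, and $\Sym^p(S^{2m-1})$ has dimension $2pm-p$.

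Hence $Y[2]\simeq R_m[1]$. This object lies in the image of $i_!$, so the counit $c\colon i_!i^*Y\to Y$ becomes an equivalence after two suspensions. Also $i^*Y\simeq R_m[-1]$. By Lemma \ref{lem:desuspend},
\begin{equation}\label{eq:SY}
MS^j(Y)\simeq MS^j(R_m[-1])\qquad\text{for all }j .
\end{equation}

We now use induction on $n$, for all $m$ at once. For $n<p$ the motive is a retract of $X^{\otimes n}$. Otherwise write $n=pj+e$ with $0\le e<p$, so that $j<n$. The subgroup $\Sigma_p\wr\Sigma_j\subset\Sigma_n$ has index prime to $p$. Therefore $S^nX$ is a retract of $S^j(Y)\otimes X^{\otimes e}$.

The object $R_m[-1]$ is a finite sum of objects $T^a[-1]$ and $T^a$ with $a\ge1$. By \eqref{eq:SY} and Theorem \ref{thm:voe}(2), $MS^j(Y)$ is a finite sum of tensor products of motives $MS^{j'}(T^a[-1])$ and $MS^{j'}(T^a)$ with $j'\le j$. The former are finite free by induction. The latter are free by Theorem \ref{thm:voe}(4), and finite because they are compact. We conclude by Lemma \ref{lem:C}(1).
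\end{proof}

\subsection{Duality}
Put $N_n=MS^n(T^2[-1])$. This is the motive of the reduced $n$-th symmetric power of $S^{3,2}=\P^1\wedge\Gm$.

\begin{proposition}\label{prop:dual}
There is an equivalence $M_n\simeq N_n^\vee\otimes T^{2n}$. In particular $M_n$ is finite free over $\C$.
\end{proposition}

\begin{proof}
Let $P_\bullet$ and $W_\bullet$ be the simplicial cones modelling $(\P^1,\infty)$ and $(\Gm,1)$. Their smash product has terms $(Z_k)_+$, where
\[
Z_k=(\P^1\amalg[k])\times(\Gm\amalg[k]).
\]
Map $Z_k$ to $\P^1$ through the first factor, sending $[k]$ to $\infty$. These maps are compatible with the simplicial structure, and induce $q_k\colon\Sym^nZ_k\to\Sym^n\P^1=\P^n$. Put
\[
\mathcal F=\operatorname{Tot}_k\,q_{k*}H\in\SH(\P^n).
\]
This is a finite limit, since the simplicial object is $2n$-skeletal. By Theorem \ref{thm:voe}(1), the direct image of $\mathcal F$ to $\C$ is $N_n^\vee$.

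We claim that $\mathcal F$ vanishes outside $\Conf_n\subset\P^n$. Each $q_k$ is a finite disjoint union of maps of the kind considered in Lemma \ref{lem:basechange}. So the stalk of $\mathcal F$ at a point $s$, with residue field $K$, is dual to the motive of the fiber over $s$. Write $s$ as a divisor $\sum m_ix_i$ on $\P^1_K$, where the closed point $x_i$ has residue field $K_i$. Up to nilpotents, the fiber is the smash product over $i$ of the norms along $K_i/K$ of the simplicial pointed smooth schemes
\[
\Sym^{m_i}(P_{\bullet,x_i}\wedge W_\bullet).
\]
Here symmetric powers are reduced, and the fiber $P_{\bullet,x}$ is $S^0$ for $x\ne\infty$ and $\Delta^1$ for $x=\infty$.

If $x_i=\infty$, the $i$-th factor is simplicially contractible. Suppose that $x_i\neq\infty$ and $m=m_i\ge2$. The object $\bigvee_a\Sym^aW_\bullet$ is the bar construction for the action of $\N_+$ on $\bigvee_a(\Sym^a\Gm)_+$ by adding the point $1$, and on $S^0$ with the generator acting by zero. So $\Sym^mW_\bullet$ is the cofiber of
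\[
(\Sym^{m-1}\Gm)_+\to(\Sym^m\Gm)_+ .
\]
For $a\ge1$ the product of the roots is a projection $\Sym^a\Gm\cong\Gm\times\A^{a-1}\to\Gm$, compatible with adding $1$. Hence this cofiber is motivically contractible. Norms of contractible objects are contractible, so the claim follows.

Over $\Conf_n$ the simplicial scheme is the one computing $f_\otimes(\Gm,1)$. By \eqref{eq:periodic}, the dual of this object is $T^{-n}\wedge f_\otimes(S^1)$. By the claim, $\mathcal F$ is the extension by zero of $H\wedge T^{-n}\wedge f_\otimes(S^1)$. The tangent bundle of $\Conf_n$ is trivial, so $\pi_!\simeq T^{-n}\wedge\pi_\sharp$, and
\[
N_n^\vee\simeq T^{-n}\wedge\pi_!\big(H\wedge f_\otimes S^1\big)\simeq T^{-2n}\wedge M_n .
\]
The last assertion follows from Proposition \ref{prop:split}.
\end{proof}

\subsection{A bound on the weights}
Let $L_n$ be the free $H$-module with one summand for each monomial of length $n$, placed in the motivic bidegree of that monomial.

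\begin{proposition}\label{prop:weights}
For each $d$, the module $\bigoplus_nN_n$ has finitely many summands of degree $d$, and
\[
\sum_nw_d(N_n)\le\sum_nw_d(L_n^\vee\otimes T^{2n}).
\]
\end{proposition}

\begin{proof}
Let $X=\A^2\setminus0$. By Theorem \ref{thm:voe}(2), $M(\Sym^rX)\simeq\bigoplus_{n\le r}N_n$. By the Dold--Thom theorem, for $r\gg0$ the space $\Sym^rX(\C)$ has the homology of $K(\Z,3)$ in degrees at most $d$. This proves finiteness. Fix such an $r\ge1$.

The projection to $N_1$ is a class $x_0\in H^{3,2}(\Sym^rX)$ that realizes to a generator of $H^3$. For $k\ge1$ put $x_k=P^{p^{k-1}}x_{k-1}$ and $y_k=\beta x_k$. Then
\begin{align*}
|x_k|&=(2p^k+1,\,p^k+1)=(4p^k,2p^k)-|\tau_k|,\\
|y_k|&=(2p^k+2,\,p^k+1)=(4p^k,2p^k)-|\xi_k| .
\end{align*}
So the products $\prod x_k^{\epsilon_k}\prod y_k^{a_k}$, with $\epsilon_k\in\{0,1\}$, have exactly the bidegrees of the summands of $\bigoplus_nL_n^\vee\otimes T^{2n}$. By the Cartan--Serre computation, the corresponding classical products form a basis of $H^*(K(\Z,3);\F_p)$. (For $p=2$ this ring is polynomial on the $x_k$, and $y_{k+1}=x_k^2$.)

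The products of degree $d$ therefore define a map from $\bigoplus_{n\le r}N_n$ to the degree $d$ summands of $\bigoplus_nL_n^\vee\otimes T^{2n}$, which induces an isomorphism on $\pi_d\re$. Now apply Lemma \ref{lem:C}(2).
\end{proof}

\section{Power operations and the motivic Steinberger theorem}\label{sec:steinberger}

\subsection{Free generation}
We work over $\Z[1/p]$. The motivic monomials in the $\bar\tau_k$ and $\bar\xi_k$ define a map $\bigoplus_nL_n\to H\wedge H$. Its source and target are free of finite type, with the same bidegrees, and it realizes to an equivalence. By Corollary \ref{cor:criterion} it is an equivalence. Write $\mathrm{pr}_n\colon H\wedge H\to L_n$ for the resulting projection.

\begin{theorem}\label{thm:free}
Let $p$ be invertible on $S$. Then $\mathrm{pr}_n\theta_n\colon H\wedge C_n(S^1)\to L_n$ is an equivalence for every $n$, and $\theta$ is an equivalence. In particular $\theta^\infty$ is surjective on $\pi_{**}$.
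\end{theorem}

\begin{proof}
By base change we may assume that $S=\operatorname{Spec}\Z[1/p]$. By Lemma \ref{lem:betti} and Theorem \ref{thm:classical}, both $\mathrm{pr}_n\theta_n$ and $\theta$ realize to equivalences.

Over $\C$, dualize $\mathrm{pr}_n\theta_n$ and use Proposition \ref{prop:dual}. We obtain a map of finite free modules
\[
\psi_n\colon L_n^\vee\otimes T^{2n}\to N_n
\]
that realizes to an equivalence. By Lemma \ref{lem:C}(2), $w_d(L_n^\vee\otimes T^{2n})\le w_d(N_n)$ for all $n$ and $d$. Proposition \ref{prop:weights} gives the opposite inequality for the sums over $n$. So all these inequalities are equalities, and Lemma \ref{lem:C}(2) shows that $\psi_n$ is an equivalence.

Thus $\mathrm{pr}_n\theta_n$ is an equivalence over $\C$. By Proposition \ref{prop:tate} and Lemma \ref{lem:spread}(1), it is one over $\Z[1/p]$. Consequently $\theta$ is a map between free modules of finite type with the same bidegrees, and Corollary \ref{cor:criterion} applies.
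\end{proof}

\subsection{Definition of the operations}\label{sub:ops}
The only monomials of length $p$ are $\bar\tau_1$ and $\bar\xi_1$. By Theorem \ref{thm:free} and \eqref{eq:periodic},
\[
H\wedge C_p(S^{2w+1,w})\simeq T^{pw}\wedge L_p=\Sigma^{2w'+1,w'}H\oplus\Sigma^{2w',w'}H,\qquad w'=pw+p-1 .
\]

\begin{definition}
Let $p$ be invertible on $S$, let $E$ be a normed $H$-algebra, and let $z\in\pi_{2w+1,w}E$. We define $Q(z)$ and $R(z)$ to be the restrictions of $\theta_p^z$ to the first and the second summand.
\end{definition}

These operations commute with base change and with maps of normed $H$-algebras.

\begin{proof}[Proof of Theorem \ref{thm:ops}]
We may work over $\Z[1/p]$. The homology of $D_{2,p}(S^{2w+1})$ has as basis $Q_1$ and $\beta Q_1$ of the fundamental class \cite[III]{CLM}. By Lemma \ref{lem:betti}, for $w\ge0$ the operations $Q$ and $R$ realize to unit multiples of $Q_1$ and $\beta Q_1$.

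The classes $Q^{\circ k}\tau_0$ and $RQ^{\circ(k-1)}\tau_0$ have the bidegrees of $\tau_k$ and $\xi_k$. By Theorem \ref{thm:classical} they realize to unit multiples of $\bar\tau_k$ and $\bar\xi_k$. Corollary \ref{cor:criterion} shows that their products form a basis.
\end{proof}

\section{The motivic Hopkins--Mahowald theorem}\label{sec:thom}

\subsection{The spherical fibration}
Let $\FEt$ be the presheaf of groupoids of finite \'etale schemes, and let $\cQ=B_\bullet\FEt$ be its bar construction for disjoint union.

\begin{definition}
The simplicial scheme $\cK$ has terms $\cK_k=\coprod_{\lambda\in\N^k}\Conf_\lambda$. A point of $\cK_k$ is a tuple $(Y_1,\dots,Y_k)$ of pairwise disjoint finite \'etale subschemes of $\A^1$. The inner face maps take the union of two neighbours, the outer face maps discard $Y_1$ or $Y_k$, and the degeneracies insert $\emptyset$. Forgetting the embeddings defines a map $\cK\to\cQ$.
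\end{definition}

If $p=2$, put $\Lambda=\one$ and $u=-1$. If $p$ is odd, put $\Lambda=\one_{(p)}$ and
\[
u=(1-p)e_+-e_-,\qquad\text{where }e_\pm=\tfrac12\big(1\pm\langle-1\rangle\big).
\]
The $e_\pm$ are complementary idempotents. In both cases $u$ is a unit of $\pi_{0,0}\Lambda$, and $\re(u)=1-p$. The spectrum $\Lambda$ is normed, and it maps to every $p$-local normed spectrum \cite[\S12]{BH}.

\begin{construction}\label{cons:thom}
For a normed spectrum $E$, the presheaf $\GL_1(E)$ has norms $\nu_f$ along finite \'etale maps $f$. They make it a functor on the category of spans whose forward map is finite \'etale \cite[\S7]{BH}. The functor on this category corepresented by the base is $\FEt$. So $u$ determines a map of presheaves of $\mathcal E_\infty$-monoids
\[
\FEt\to\GL_1(\Lambda),\qquad(f\colon Y\to U)\mapsto\nu_f(u),
\]
and hence a map $\cQ\to B\GL_1(\Lambda)$. For a presheaf $\cX$ over $\cQ$, let $\Th(\cX)$ be the motivic Thom spectrum of the composite \cite[\S16]{BH}. This functor preserves colimits and Zariski covers. It sends products, mapped to $\cQ$ by disjoint union, to smash products. The formation of $\Th(\cK)$ commutes with base change, since the $\cK_k$ are smooth.

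Suppose that $E$ is a normed $\Lambda$-algebra in which $u=1$. By the Yoneda lemma, $\FEt\to\GL_1(E)$ is null as a map of $\mathcal E_\infty$-monoids. We obtain Thom isomorphisms $E\wedge\Th(\cX)\simeq E\wedge\cX_+$ and unital Thom classes $\Th(\cX)\to E$, naturally in $\cX$. For $E=H$ and $\cX=\cK$, this defines $t$.
\end{construction}

\subsection{The homology of the Thom spectrum}
The following is an algebraic form of Snaith's splitting.

\begin{lemma}\label{lem:snaith}
We have $\Sigma^\infty_+\cK\simeq\bigoplus_nC_n(S^1)$.
\end{lemma}

\begin{proof}
Let $\cK_{\le n}\subset\cK$ consist of the tuples of total degree at most $n$. By \eqref{eq:model}, $\cK_{\le n}/\cK_{\le n-1}=C_n(S^1)$. Similarly, $C_n(S^1_+)$ is given in simplicial degree $k$ by configurations of $n$ points with labels in $\{0,1,\dots,k\}$. Deleting the points labelled $0$ defines $C_n(S^1_+)\to(\cK_{\le n})_+$. The composite of this map with the projection to $C_n(S^1)$ is obtained by applying $C_n$ to $S^1_+\to S^1$. The latter has a section in $\SH(S)$, so the filtration splits.
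\end{proof}

\begin{proposition}\label{prop:homology}
Over $\Z[1/p]$, the map $H\wedge t\colon H\wedge\Th(\cK)\to H\wedge H$ is an equivalence.
\end{proposition}

\begin{proof}
By the Thom isomorphism, Lemma \ref{lem:snaith} and Theorem \ref{thm:free}, the source is free with the same bidegrees as the target. By Corollary \ref{cor:criterion} it suffices to check the claim after realization.

Let $\cQ^c$ be the constant presheaf given by the bar construction on the groupoid of finite sets. The map $\cQ^c\to\cQ$ realizes to an equivalence, because each $B\Sigma_n\to B_\et\Sigma_n$ does. By Segal's theorem \cite{Seg}, the map $\re\,\cK\to\re\,\cQ\simeq\re\,\cQ^c$ is the standard map $\Omega^2S^3\to\Omega^\infty\Sigma^\infty S^1$.

The spectrum $\Th(\cQ^c)$ is an ordinary colimit. So it realizes to the Thom spectrum of the infinite loop map $\Omega^\infty\Sigma^\infty S^1\to B\GL_1(\re\,\Lambda)$ determined by $1-p$. Its Thom class realizes to the unique unital mod $p$ Thom class. By naturality of the Thom isomorphism, $\re(H\wedge t)$ is identified on homotopy groups with
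\[
H_*(\Omega^2S^3)\to H_*(\Omega^\infty\Sigma^\infty S^1)\cong H_*\big(\re\,\Th(\cQ^c)\big)\to\cA_* .
\]
This is the map induced by the Thom class in the classical Hopkins--Mahowald theorem, so it is an isomorphism.
\end{proof}

\subsection{A multiplication}
In topology one multiplies two configurations by moving them far apart. There is a stable algebraic substitute. Write $1\colon\Lambda\to\Th(\cK)$ for the map induced by the base point.

\begin{lemma}\label{lem:mult}
There is a map $\mu\colon\Th(\cK)\wedge\Th(\cK)\to\Th(\cK)$ such that $\mu\circ(\mathrm{id}\wedge1)$ is an equivalence. Hence any element of $\pi_{**}\Lambda$ that annihilates $1$ acts as zero on $\Th(\cK)$.
\end{lemma}

\begin{proof}
Put $\cY=\cK\times\cK$, so that $\Th(\cY)=\Th(\cK)\wedge\Th(\cK)$. For a point of $\cY_k$, write $Y$ and $Y'$ for the unions of its two tuples. Let $V_k\subset\cY_k\times\A^1$ be the locus of those $(Y,Y',a)$ for which $Y$ meets the translate $Y'+a$. It is cut out by a resultant which, up to sign, is monic in $a$. So $V_k$ is finite over $\cY_k$, and therefore closed in $\cY_k\times\P^1$.

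The simplicial operators do not enlarge $Y$ or $Y'$. Thus the complements of the $V_k$ form simplicial open subschemes $\cU\subset\cY\times\A^1$ and $\overline{\cU}\subset\cY\times\P^1$. Together, $\overline{\cU}$ and $\cY\times\A^1$ cover $\cY\times\P^1$, and their intersection is $\cU$. The resulting pushout square of Thom spectra is also a pullback:
\[
\Th(\cU)\simeq\Th(\overline{\cU})\times_{\Th(\cY)\wedge\P^1_+}\big(\Th(\cY)\wedge\A^1_+\big).
\]
Consider the section $\infty$ of $\overline{\cU}\to\cY$ and the section $0$ of $\cY\times\A^1\to\cY$. A fixed $\A^1$-path from $0$ to $\infty$ in $\P^1$ makes them homotopic in $\Th(\cY)\wedge\P^1_+$. They therefore define a map $s\colon\Th(\cY)\to\Th(\cU)$.

The formula $(Y_i,Y'_i,a)\mapsto(Y_i\amalg(Y'_i+a))$ defines a map $m\colon\cU\to\cK$ over $\cQ$. Put $\mu=\Th(m)\circ s$. The construction is compatible with restriction to $\cK\times\{\emptyset\}\subset\cY$. There $\cU$ becomes $\cK\times\A^1$, the map $m$ becomes the projection, and $s$ becomes the zero section. This proves the first claim. The second follows, because the action of $x\in\pi_{**}\Lambda$ is, up to an equivalence, $\mu\circ(\mathrm{id}\wedge x1)$.
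\end{proof}

\begin{lemma}\label{lem:nil}
Over a perfect field $k$ of characteristic different from $p$, both $p$ and $\eta$ act as zero on $\Th(\cK)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mult} it suffices to show that they annihilate $1$. A finite \'etale subscheme $f\colon Y\to U$ of $\A^1_U$ is a $1$-simplex of $\cK(U)$, hence a loop. The Thom spectrum of this loop is the cofiber of $1-\nu_f(u)$. Consequently
\begin{equation}\label{eq:relation}
(1-\nu_f(u))\cdot1=0\quad\text{in }\pi_{0,0}\big(\Th(\cK)_U\big).
\end{equation}
Taking $Y$ to be a single point shows that $1-u$ annihilates $1$.

If $p$ is odd, then $1-u=pe_++2e_-$. So $e_-$ and $p$ annihilate $1$. Since $\eta e_+=0$ \cite{Mor}, so does $\eta$.

If $p=2$, then $1-u=2$. Take $U=\Gm$, with coordinate $a$, and $Y=\{x^2=a\}$. The formula for the norm of a sum \cite[\S7]{BH} gives
\[
0=\nu_f(1-1)=1+\nu_f(-1)-\mathrm{tr}_f(1).
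\]
The transfer $\mathrm{tr}_f(1)$ is the trace form $\langle2\rangle+\langle2a\rangle$ \cite{Hoy}. Since $\langle a\rangle=1+\eta[a]$, we find
\[
1-\nu_f(-1)=(2-2\langle2\rangle)-\langle2\rangle\eta[a].
\]
Under the splitting $\Sigma^\infty_+\Gm\simeq\one\oplus S^{1,1}$, the component of this class on $S^{1,1}$ is $-\langle2\rangle\eta$. As $\langle2\rangle$ is a unit, \eqref{eq:relation} shows that $\eta$ annihilates $1$.
\end{proof}

\begin{theorem}\label{thm:HM}
If $p$ is invertible on $S$, then $t\colon\Th(\cK)\to H$ is an equivalence.
\end{theorem}

\begin{proof}
We may assume that $S=\operatorname{Spec}\Z[1/p]$, and then that $S$ is the spectrum of a prime field. Let $Z$ be the cofiber of $t$. It is connective for the homotopy $t$-structure, since $\Th(\cK)$ and $H$ are. By Lemma \ref{lem:nil}, $p^2$ and $\eta^2$ act as zero on $Z$. By Proposition \ref{prop:homology}, $H\wedge Z=0$.

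Suppose that $Z\ne0$, and let $\Pi$ be its lowest nonzero homotopy module. By Morel's theorem \cite{Mor}, the zeroth homotopy module of $H$ is the quotient of that of $\one$ by $p$ and $\eta$. So $\Pi/(p,\eta)$ is a homotopy module of $H\wedge Z$, and it vanishes. Since $p$ and $\eta$ act nilpotently, $\Pi=0$. This is a contradiction.
\end{proof}

\begin{corollary}
Let $p$ be invertible on $S$, and let $E$ be a normed spectrum with $p=0$ in $\pi_{0,0}E$. If $p$ is odd, assume also that $\langle-1\rangle=1$ in $\pi_{0,0}E$. Then there is a unital map $H\to E$, and $E$ is a retract of the $H$-module $H\wedge E$.
\end{corollary}

\begin{proof}
The hypotheses imply that $u=1$ in $E$. Construction \ref{cons:thom} gives a unital map $H\simeq\Th(\cK)\to E$. The composite $E\to H\wedge E\to E\wedge E\to E$ is the identity.
\end{proof}

For $p=2$, this corollary is also a consequence of the splitting theorem of \cite{BEH3}.

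\begin{remark}
The spectra $\Th(\cK_{\le n})$ filter $H$ as the Brown--Gitler spectra do in topology. By the proof of Lemma \ref{lem:snaith}, each map $H\wedge\Th(\cK_{\le n})\to H\wedge H$ is a split injection, and its source is equivalent to $\bigoplus_{m\le n}L_m$.
\end{remark}

\section{At the characteristic}\label{sec:char}

\begin{lemma}\label{lem:char}
Over a field of characteristic $p$, we have $\pi_{a,b}(H\wedge B_\et G_+)=0$ for every finite group $G$ and all $b>0$.
\end{lemma}

\begin{proof}
Let $P\subset G$ be a Sylow $p$-subgroup. The geometric approximations to $B_\et P\to B_\et G$ are finite \'etale maps of degree prime to $p$. By the transfer, $\pi_{**}(H\wedge B_\et P_+)\to\pi_{**}(H\wedge B_\et G_+)$ is surjective.

Embed $P$ in a group $U$ of upper unitriangular matrices. All $U$-torsors are Zariski locally trivial. The scheme $U$ is an affine space, and so is its homogeneous space $U/P$ \cite{Ros}. Hence $B_\et P\to B_\et U$ and $*\to B_\et U$ are motivic equivalences. Thus $H\wedge B_\et P_+\simeq H$, and $\pi_{a,b}H=0$ for $b>0$.
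\end{proof}

\begin{theorem}\label{thm:char}
If $p$ is not invertible on $S$, then $\xi_1$ lies neither in the image of $\pi_{**}(\theta^\infty)$ nor in that of $\pi_{**}(H\wedge t)$. So statements \textup{(2)}, \textup{(3)} and \textup{(4)} of Theorem \ref{thm:main} all fail.
\end{theorem}

\begin{proof}
By base change we may replace $S$ by a residue field of characteristic $p$. There $\xi_1\in\cA_{2p-2,p-1}$ is nonzero \cite[Theorem 7.1]{BHop}.

Both $D_n(S^1)$ and $\Sigma^\infty_+\cQ$ are geometric realizations of sums of spectra $\Sigma^\infty_+B_\et G$, with $G$ a product of symmetric groups. By Lemma \ref{lem:char}, their $H$-homology vanishes in positive weights. This proves the claim for $\theta^\infty$. It also proves the claim for $H\wedge t$, which factors through $H\wedge\Th(\cQ)\simeq H\wedge\cQ_+$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\appendix

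\section{Maps between Tate motives}\label{app:tate}

Let $\cT$ be the thick subcategory of $H$-modules generated by the $T^w\wedge H$, for $w\in\Z$. An $H$-module is \emph{free} if it is a sum of modules $\Sigma^{d,w}H$. We call $d$ the \emph{degree} and $w$ the \emph{weight} of such a summand. A free module is of \emph{finite type} if its weights are nonnegative and, for each $c$, only finitely many summands have $d-w\le c$. For example, $H\wedge H$ is of finite type. If a free module $E$ has finitely many summands of degree $d$, we write $w_d(E)$ for the sum of their weights.

\begin{lemma}\label{lem:C}
The following hold over $\C$.
\begin{enumerate}
\item A retract of a finite free module is finite free.
\item Let $\varphi\colon E\to E'$ be a map of free modules, each having finitely many summands of degree $d$. Suppose that $\pi_d\re\,\varphi$ is an isomorphism. Then $w_d(E)\le w_d(E')$. Equality holds if and only if $\varphi$ restricts to an equivalence between the sums of the summands of degree $d$.
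\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^{**}(\C)=\F_p[\tau]$, where $\tau\in H^{0,1}$ realizes to a unit. For (1), the retract is cellular, and its homotopy is a finitely generated graded projective $\F_p[\tau]$-module, hence free.

For (2), note that $\varphi$ has no components between summands of different degrees. In degree $d$ it is a square matrix. The entry from weight $w$ to weight $w'$ is a scalar multiple of $\tau^{w'-w}$, and it vanishes if $w'<w$. The determinant is nonzero, because its realization is. It is therefore a unit times $\tau^{w_d(E')-w_d(E)}$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\varphi\colon E\to E'$ be a map of $H$-modules over $\Z[1/p]$ that becomes an equivalence over $\C$. Then $\varphi$ is an equivalence in each of the following cases.
\begin{enumerate}
\item $E$ and $E'$ lie in $\cT$.
\item $E$ and $E'$ are free of finite type.
\end{enumerate}
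\end{lemma}

\begin{proof}
Over $\Z[1/p]$ and over any field, $H^{*,b}=0$ for $b<0$, and $H^{*,0}$ is $\F_p$, concentrated in degree $0$.

(1) It follows that the cofiber $Z$ of $\varphi$ has a finite filtration with graded pieces $V_w\otimes T^w\wedge H$, where the $V_w$ are perfect complexes of $\F_p$-vector spaces. Suppose that $Z\ne0$, and let $w$ be least with $V_w\ne0$. Then $H^{*,w}(Z_\C)$ is dual to the homology of $V_w$. This contradicts $Z_\C=0$.

(2) It suffices to check the claim over each residue field $k$, where in addition $H^{a,b}(k)=0$ for $a>b$. So for each $c$, the map $\varphi_k$ preserves the finite sums formed by the summands with $d-w\le c$. On these sums it is block triangular with respect to weight. The diagonal blocks connect summands of equal bidegree. They are matrices over $H^{0,0}(\Z[1/p])=\F_p$, so they agree with the diagonal blocks of $\varphi_\C$. These are invertible, as one sees by reducing $\varphi_\C$ modulo $\tau$.
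\end{proof}

\begin{corollary}\label{cor:criterion}
Let $E$ and $E'$ be free modules of finite type over $\Z[1/p]$, with the same number of summands in each bidegree. Then any map $E\to E'$ that realizes to an equivalence is an equivalence.
\end{corollary}

\begin{proof}
Combine Lemmas \ref{lem:C}(2) and \ref{lem:spread}(2).
\end{proof}

\section{A base change lemma}

\begin{lemma}\label{lem:basechange}
Let a finite group $\Gamma$ act on a projective $\C$-variety $Z$ and on a finite set $I$. Let $Z\to B$ be a $\Gamma$-invariant morphism to a variety, and let
\[
q\colon(Z\times\Gm^I)/\Gamma\to B
\]
be the induced map. Then the formation of $q_*H$ commutes with base change to every point of $B$.
\end{lemma}

\begin{proof}
For a subgroup $G\subset\Gamma$ and a quasi-projective $G$-variety $V$, let $h_G(V)\in\SH(B)$ be the direct image of $H$ from $(Z\times V)/G$. Call this object \emph{good} if its formation commutes with base change to points. The equivalences used below all remain valid after base change on $B$.

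If $V$ is projective, then $h_G(V)$ is good by proper base change. If $V\to V'$ is an equivariant vector bundle, then $h_G(V')\simeq h_G(V)$, because the scaling homotopy descends to the quotients. In particular $h_\Gamma(\A^I)$ is good.

We use induction on $|I|$, for all $\Gamma$ and $Z$. Let $U_j\subset\A^I$ be the open subscheme where at most $j$ coordinates vanish. Then $U_0=\Gm^I$ and $U_{|I|}=\A^I$. So it suffices to show, for $j\ge1$, that the fiber of $h_\Gamma(U_j)\to h_\Gamma(U_{j-1})$ is good.

Let $J$ run through representatives for the $\Gamma$-orbits of $j$-element subsets of $I$, and let $\Gamma_J$ be the stabilizer of $J$. The stabilizer of any point of $Z\times\Gm^{I\setminus J}\times0$ is contained in $\Gamma_J$. Hence the map
\[
\coprod_J(Z\times\Gm^{I\setminus J}\times\A^J)/\Gamma_J\longrightarrow(Z\times U_j)/\Gamma
\]
is \'etale along the zero sections. It identifies their union with the complement of $(Z\times U_{j-1})/\Gamma$. By Nisnevich excision, our fiber is the sum over $J$ of the fibers of
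\[
h_{\Gamma_J}(\Gm^{I\setminus J}\times\A^J)\to h_{\Gamma_J}\big(\Gm^{I\setminus J}\times(\A^J\setminus0)\big).
\]
By Zariski excision we may replace $\A^J$ by $\P(\A^J\oplus\A^1)$. The complement of $0$ in this projective space is an equivariant line bundle over $\P(\A^J)$. We thus obtain the fiber of
\[
h_{\Gamma_J}\big(\Gm^{I\setminus J}\times\P(\A^J\oplus\A^1)\big)\to h_{\Gamma_J}\big(\Gm^{I\setminus J}\times\P(\A^J)\big).
\]
Both terms are good by induction, applied to the product of $Z$ with the projective space.
\end{proof}

\end{document}
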